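\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\KK{\mathcal{K}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{A superpolynomial lower bound for unique sink orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finding the sink of an acyclic unique sink orientation of the $n$-cube takes $n^{\Omega(\log n)}$ vertex evaluations.
The bound holds for randomized and quantum algorithms, even if every evaluation also returns the value of an objective function inducing the orientation.
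It follows that LP-type problems cannot be solved with polynomially many primitive operations.
Thus these combinatorial axioms, which classical and tropical linear programs have in common, do not suffice for a polynomial algorithm.
\end{abstract}

\maketitle

\section{Introduction}

Unique sink orientations are a common abstraction of several problems in optimization.
They are the orientations of the graph of the $n$-cube in which every face has exactly one sink.
They arise from linear complementarity problems~\cite{SW78}, linear programs~\cite{GS06}, smallest enclosing balls~\cite{SW01} and games on graphs~\cite{Lud95,BV05}.
In each case, the sink of the whole cube encodes the solution.
An algorithm accesses the orientation by \emph{vertex evaluations}: it names any vertex and learns the directions of the incident edges.
Since the work of Szab\'o and Welzl~\cite{SW01}, the main question has been whether polynomially many evaluations suffice to find the sink.
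We show that they do not.

Our motivation comes from tropical linear programming, the problem of finding a solution of
\begin{equation}\label{eq:tlp}
  \max_{j\in J_i}\,(a_{ij}+x_j)\ \ge\ \max_{j\notin J_i}\,(a_{ij}+x_j)\qquad\text{for all } i\in[m]\enspace .
\end{equation}
This problem is equivalent to mean payoff games~\cite{AGG12}.
Loho and V\'egh~\cite{LV20} developed convexity over the signed tropical numbers, including a Farkas lemma, in order to attack it with polyhedral combinatorics.
As a model for such a theory they name oriented matroids, in which nothing but signs is left of a linear program.
Two classical approaches to~\eqref{eq:tlp} are indeed steered by signs: the tropical simplex method~\cite{ABGJ14} and strategy improvement.
For the latter, the strategies of one player are the vertices of a cube, and the improving switches form an acyclic unique sink orientation.
An efficient algorithm for finding sinks would therefore solve~\eqref{eq:tlp} without looking at the magnitudes of the coefficients.

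Mean payoff games have recently been solved in strongly polynomial time by OpenAI; see Comin~\cite{Com26} for an account and for explicit bounds.
That algorithm also consults an oracle returning signs.
However, it queries numerical vectors, and it relies on the sign being correct in a coordinate of largest error.
This leaves open whether the unique sink property alone, which holds for a much wider range of problems, already forces tractability.

\subsection{Our contributions}

An injective function on the vertices of the cube is \emph{completely unimodal} if every face has exactly one local minimum.
Directing each edge towards the smaller value yields precisely the acyclic unique sink orientations.
A \emph{query} returns the value at a vertex and the directions of all incident edges.
Logarithms are to base two.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is a probability distribution on the completely unimodal functions on the $n$-cube with the following property.
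Every deterministic, randomized or quantum algorithm making at most $n^{(\log n)/25}$ queries finds the minimum with probability at most $2^{-n^{1/13}}$.

In particular, finding the sink of an acyclic unique sink orientation takes $n^{\Omega(\log n)}$ vertex evaluations.
\end{theorem}

The best earlier bound known to us is $\Omega(n^2/\log n)$, for deterministic algorithms~\cite{SS04}.
Theorem~\ref{thm:main} covers all pivot rules and improvement schemes that work with such queries, whatever memory, randomness or jumps they use.
It carries over to LP-type problems (Corollary~\ref{cor:lptype}).

The hard functions implement a counter with $\Theta(\log n)$ digits, each taking $n^{\Theta(1)}$ values.
Every step of a digit has a secret sign vector.
A vertex performs the step by nearly agreeing with this vector on a small block of coordinates, and the block is then frozen.
Freezing alone allows at most $n$ steps.
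But a step of a higher digit releases all coordinates frozen by the lower digits, which start again with new secrets.
We show that a query is very unlikely to reveal more than the next secret of the lowest digit (Proposition~\ref{prop:simulation}).
Hence an algorithm has to count through all values.

There are two obstacles.
First, the orientations before and after a step are unrelated, and they must be glued together without exposing the secrets of higher digits.
We do this by \emph{guards} (Definition~\ref{def:run}).
A vertex that has not performed a step keeps some outgoing edges as evidence of this fact, and the lower digits may not overwrite too many of them.
This one rule makes the function completely unimodal (Proposition~\ref{prop:unimodal}).

Second, the rule stays invisible only at vertices with many outgoing edges.
If a step depended on one fixed block, an algorithm could spoil that block, solve the remaining face, and so reach a vertex with few outgoing edges.
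We therefore offer all blocks of a secret partition, one after the other.
Spoiling many of them costs many outgoing edges, and a constant fraction of these serves as evidence for the next digit.

We do not determine the exact query complexity: for acyclic orientations, a gap remains between our bound and the randomized upper bound $2^{O(\sqrt n)}$.
We also prove nothing about oriented matroid programs, which satisfy stronger axioms.

\subsection{Related work}

Unique sink orientations go back to Stickney and Watson~\cite{SW78}, and completely unimodal functions to~\cite{HSLW88,WH88}.
Szab\'o and Welzl~\cite{SW01} gave a deterministic algorithm with $O(1.61^n)$ evaluations.
In the acyclic case, the randomized method of Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW96} needs $2^{O(\sqrt n)}$ evaluations in expectation~\cite{Gar02}; see~\cite{Zwi26} for recent work on methods of this kind.

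The closest predecessor of our result is the lower bound of Schurr and Szab\'o~\cite{SS04}.
Their adversary hides a face all of whose external edges are incoming, and restarts the search inside it.
We take the idea of restarting from them.
Guards and the sequence of offered blocks are what allow us to nest restarts.

Much larger lower bounds are known for particular algorithms, on abstract cubes~\cite{Mat94,MS06} as well as on games and linear programs~\cite{Fri11,FHZ11}.
The latter constructions also simulate counters.
Exponential bounds for all algorithms are known in models with fewer axioms.
Aldous~\cite{Ald83} proved one for local search, where nothing is required of the proper faces.
G\"artner~\cite{Gar95} proved one for deterministic algorithms on abstract optimization problems.

The method of revealing independent secrets one at a time is standard in oracle complexity, see~\cite{Nem94}.
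For quantum algorithms we combine it with the hybrid argument of~\cite{BBBV97}, as was done for convex optimization in~\cite{GKNS21}.

\section{Signs and orientations}

We collect the terminology and two elementary tools.

\subsection{Target maps}

The vertices of the $n$-cube are the sign vectors $Q_n=\{+,-\}^n$.
A face is obtained by fixing some of the coordinates.
We encode an orientation by its \emph{target map} $f\colon Q_n\to Q_n$, where $f_i(x)$ is the $i$th coordinate of the head of the edge at $x$ in direction $i$.
This edge leaves $x$ if and only if $f_i(x)=-x_i$, and $x$ is a sink if and only if $f(x)=x$.
A query to a completely unimodal function $\varphi$ with target map $f$ returns the pair $(\varphi(x),f(x))$.
The computation between queries is not restricted.

Szab\'o and Welzl~\cite{SW01} showed that a map $f$ is the target map of a unique sink orientation if and only if
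\begin{equation}\label{eq:sw}
  \text{for all } x\ne y \text{ there is an } i \text{ with } x_i\ne y_i \text{ and } f_i(x)=f_i(y)\enspace .
\end{equation}
We use the following ordered version of this condition.

\begin{lemma}\label{lem:criterion}
Let $\varphi\colon Q_n\to\mathbb{R}$ be injective and let $f\colon Q_n\to Q_n$.
Suppose that whenever $\varphi(x)>\varphi(y)$, there is an $i\in[n]$ with
\begin{equation}\label{eq:criterion}
  f_i(x)=f_i(y)=y_i=-x_i\enspace .
\end{equation}
Then $\varphi$ is completely unimodal and $f$ is its target map.
\end{lemma}
\begin{proof}
If $x$ and $y$ are adjacent, then $i$ must be the direction of their edge.
So~\eqref{eq:criterion} shows that $f$ is the target map of the orientation induced by $\varphi$.
Now let $y$ be the minimum of a face and let $x$ be another vertex of this face.
The direction $i$ in~\eqref{eq:criterion} belongs to the face, and the edge in this direction leaves $x$.
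Hence $x$ is not a local minimum of the face.
\end{proof}

\begin{remark}
Identify $+$ and $-$ with the signed tropical numbers $0$ and $\ominus 0$.
In the notation of~\cite{LV20}, the answer at a non-minimal vertex $x$ defines the closed signed tropical halfspace
\[
  \Bigl\{\, y \Bigm| \bigoplus_{i\,:\,f_i(x)\ne x_i} f_i(x)\odot y_i \ \vDash\ \mathbb{O} \Bigr\}\enspace .
\]
A vertex $y$ lies in it if and only if one of the terms is positive.
So the halfspace contains all vertices better than $x$, but not $x$ itself.
In this sense, a query is a call to a signed tropical separation oracle.
\end{remark}

\subsection{Sampling}

The next lemma is a standard tail bound; its proof is given in the Appendix.

\begin{lemma}\label{lem:sampling}
Let $E\subseteq N$ be finite sets and let $B$ be a uniformly random $k$-element subset of $N$.
Independently of $B$, let $E'$ contain each element of $E$ independently with probability $p$.
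If $kp|E|/|N|\ge 2t$, then $\Pr(|B\cap E'|<t)\le e^{-t/4}$.
\end{lemma}

\section{Guarded counters}\label{sec:construction}

\subsection{Keys and runs}

We fix an integer $\ell\ge1$ and set
\begin{equation}\label{eq:parameters}
  k=2^{5\ell},\qquad r=2^{6\ell},\qquad n=2^{\ell+1}rk=2^{12\ell+1},\qquad t_h=16^{-h}k\quad(0\le h\le\ell)\enspace .
\end{equation}
Here $k$ is the size of a block, $r$ is the number of values of a digit, and $t_h$ is the tolerance of the $h$th digit.
Note that $t_h\ge t_\ell=2^\ell$.
Other dimensions are treated at the end of Section~\ref{sec:lower}.

Consider the complete ordered $r$-ary tree with $r^\ell$ leaves.
The leaves have \emph{height} $1$ and the root has height $\ell+1$.
We write $h(v)$ for the height of a node $v$.
Each node $v$ other than the root carries a \emph{key}, which consists of a sign vector $w^v\in Q_n$ and a linear order $\pi^v$ on $[n]$.
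In this section, the keys are arbitrary.

\begin{definition}[Run]\label{def:run}
The \emph{run} on a vertex $x\in Q_n$ maintains
\begin{itemize}
\item a working vector $z\in Q_n$, initially $(+,\dots,+)$;
\item a set $N$ of \emph{free} coordinates, initially $[n]$;
\item a set of nodes called \emph{guards}, initially empty;
\item a word of bits called the \emph{record}, initially empty.
\end{itemize}
Each visited node $v$ receives a set $N_v\subseteq[n]$, which is partitioned into \emph{blocks}.
For the root we set $N_{\mathrm{root}}=[n]$.

Let $u$ be a guard.
A coordinate $i\in N_u$ is \emph{intact} for $u$ if $z_i$ has been equal to $w^u_i$ ever since $u$ became a guard.
It is a \emph{witness} for $u$ if, in addition, $x_i\ne w^u_i$.
The guard $u$ is \emph{satisfied} if each of its blocks contains at least $t_{h(u)}$ witnesses.

To \emph{write} a sign vector $w$ on a set $L$, we consider replacing $z_i$ by $w_i$ for all $i\in L$.
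If all guards would still be satisfied, we make the replacement and record $1$.
Otherwise the write is \emph{refused}: we leave $z$ unchanged, record $0$ and end the run.

The run starts by visiting the first child of the root.
A visit of a node $v$ with parent $u$ proceeds as follows.
\begin{enumerate}[(1)]
\item Set $N_v=N$. List $N_v$ in the order $\pi^v$ and cut the list into blocks $B_1,\dots,B_m$ of size $k$.
\item For $j=1,\dots,m$, first write $w^v$ on $B_j$.
Then, if $x$ differs from $w^v$ in fewer than $t_{h(v)}$ coordinates of $B_j$, \emph{accept} $B_j$, record $0$ and go to~(4).
Otherwise \emph{reject} $B_j$ and record~$1$.
\item All blocks were rejected, and $z$ agrees with $w^v$ on $N_v$. Make $v$ a guard.
If $v$ is a leaf, end the run. Otherwise visit the first child of $v$.
\item The node $v$ is \emph{passed}. Remove $B_1,\dots,B_j$ from $N$.
If $v$ has a next sibling and $|N|\ge|N_u|/2$, visit that sibling.
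Otherwise write $w^v$ on $N$ and end the run.
\end{enumerate}
We denote the final value of $z$ by $f(x)$.
\end{definition}

The size of $N$ is always a multiple of $k$, so step~(1) is well defined.
The run only moves to first children and to next siblings; it never returns to a parent.

\begin{example}
We illustrate the refusal of a write on a square, ignoring the sizes in~\eqref{eq:parameters}.
Suppose that a node has sign vector $(+,+)$, tolerance $1$ and the single block $\{1,2\}$.
Suppose that, if it becomes a guard, the only later write tries to put $-$ in the second coordinate.

For $x=(+,+)$ the block is accepted, and the target is $(+,+)$.
For $x=(-,+)$ and $x=(-,-)$ the first coordinate is a witness, so the write succeeds and the target is $(+,-)$.
For $x=(+,-)$ the write would destroy the only witness, so it is refused and the target is $(+,+)$.
The resulting orientation consists of the path
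\[
  (-,+)\to(-,-)\to(+,-)\to(+,+)
\]
and the edge $(-,+)\to(+,+)$.
Without the refusal, $(+,-)$ would be a second sink.
\end{example}

\begin{lemma}\label{lem:basic}
Runs have the following properties.
\begin{enumerate}[(a)]
\item\label{it:free} Only free coordinates are written, and the set $N$ never grows.
\item\label{it:guard} Each guard stays satisfied until the end of the run.
\item\label{it:state} At every moment, the vector $z$, the set $N$, the visited nodes, their blocks and the intact coordinates depend on $x$ only through the bits recorded so far.
No complete record is a proper prefix of another.
\item\label{it:size} If $v$ is a visited descendant of $u$, then $N_v\subseteq N_u$ and $|N_v|\ge 2^{h(v)-h(u)}|N_u|$.
In particular, $|N_u|\ge4rk$ if $u$ is the root or a visited node with $h(u)\ge2$.
\item\label{it:length} The record has at most $n$ bits.
\end{enumerate}
\end{lemma}
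\begin{proof}
Part~\eqref{it:free} is immediate.
A new guard is satisfied because all its blocks were rejected, and writes that would change this are refused; this gives~\eqref{it:guard}.
Part~\eqref{it:state} holds because every decision that involves $x$ is recorded.
For~\eqref{it:size}, a visited child $v$ of $u$ has $|N_v|\ge|N_u|/2$ by steps~(3) and~(4), and $n/2^{\ell-1}=4rk$.
For~\eqref{it:length}, the blocks written in step~(2) at passed nodes are pairwise disjoint, and at most one visited node of each height is not passed.
So the record has at most $2(\ell+1)n/k+1\le n$ bits.
\end{proof}

\subsection{The objective function}

\begin{definition}\label{def:phi}
Let $\varphi(x)$ be the integer whose three digits in base $2^n$ are, from the most significant to the least significant:
\begin{itemize}
\item the record of the run on $x$, padded on the right with zeros to $n$ bits;
\item the number of coordinates in which $x$ and $f(x)$ differ;
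\item the vector $x$, read as a binary number.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:unimodal}
For every choice of keys, $\varphi$ is completely unimodal and $f$ is its target map.
\end{proposition}
\begin{proof}
The function $\varphi$ is injective because of its last digit.
Let $\varphi(x)>\varphi(y)$.
By Lemma~\ref{lem:criterion}, it suffices to find a coordinate $i$ with~\eqref{eq:criterion}.

Suppose first that $x$ and $y$ have the same record.
Then $f(x)=f(y)$ by Lemma~\ref{lem:basic}\eqref{it:state}.
The vertex $x$ differs from this vector in at least as many coordinates as $y$ does, and $x\ne y$.
So there is a coordinate in which $x$ differs from it and $y$ does not, as required.

Otherwise, consider the first bit in which the records differ.
It is $1$ for $x$ and $0$ for $y$, and up to this moment both runs are in the same state.

\smallskip
\noindent{\sl Case I: the bit belongs to a write.}
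The write is refused for $y$ because of some guard $u$ and one of its blocks $B$.
Let $K\subseteq B$ be the set of coordinates that are intact for $u$ after the write.
Then $y$ differs from $w^u$ in fewer than $t_{h(u)}$ coordinates of $K$.
These coordinates were also intact before the write, when the run on $y$ ends.
Hence $f(y)$ agrees with $w^u$ on $K$.

The run on $x$ performs the write.
By Lemma~\ref{lem:basic}\eqref{it:guard}, it ends with at least $t_{h(u)}$ witnesses for $u$ in $B$.
They lie in $K$ and satisfy $f_i(x)=w^u_i=-x_i$.
At least one of them has $y_i=w^u_i$, and this one satisfies~\eqref{eq:criterion}.

\smallskip
\noindent{\sl Case II: the bit belongs to a block $B$ of a node $v$.}
The block is accepted for $y$.
So $y$ differs from $w^v$ in fewer than $t_{h(v)}$ coordinates of $B$.
As $B$ is then removed from $N$, the vector $f(y)$ agrees with $w^v$ on $B$.

The block is rejected for $x$.
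We claim that at least $t_{h(v)}$ coordinates $i\in B$ satisfy $f_i(x)=w^v_i=-x_i$.
If $v$ becomes a guard in the run on $x$, this follows from Lemma~\ref{lem:basic}\eqref{it:guard}.
If not, this run ends within step~(2) or passes $v$ at a later block.
Then $B$ is never written again, and the claim holds because $B$ was rejected.
Again, one of these coordinates has $y_i=w^v_i$, and it satisfies~\eqref{eq:criterion}.
\end{proof}

\section{The lower bound}\label{sec:lower}

From now on, all sign vectors $w^v$ and all orders $\pi^v$ are independent and uniformly random.
We first state the results; the proofs follow in Section~\ref{sec:proofs}.

Number the leaves $1,\dots,r^\ell$ from left to right, and fix $s\in[r^\ell]$.
A node other than the root is \emph{old} at time $s$ if all leaves of its subtree have numbers less than $s$.
It is \emph{current} if its subtree contains leaf $s$.
Let $\KK_s$ be the collection of the keys of the old nodes.
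For $s<r^\ell$, the collection $\KK_{s+1}$ contains $\KK_s$ and the key of leaf $s$.
We set
\[
  \eps=n\exp(-2^{\ell-2})\enspace .
\]

The key step is to show that a query at time $s$ can almost always be answered without the keys of the current inner nodes.

\begin{proposition}[Simulation]\label{prop:simulation}
For each $s\in[r^\ell]$ there is a map $a_s$ on $Q_n$, determined by $\KK_s$ and the key of leaf $s$, with the following property.
For every $x\in Q_n$ and every value of $\KK_s$, with conditional probability at least $1-\eps$,
\begin{enumerate}[(i)]
\item $(\varphi(x),f(x))=a_s(x)$, and
\item at least $16^{-\ell}n/4$ edges leave $x$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:explicit}
Let $q<r^\ell=2^{6\ell^2}$.
A randomized algorithm making $q$ queries finds the minimum of $\varphi$ with probability at most $(q+1)\eps$.
A quantum algorithm does so with probability at most $(2q+1)^2\eps$.
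\end{theorem}

\begin{remark}
By part~(ii) of Proposition~\ref{prop:simulation}, the same bounds hold for finding any vertex with fewer than $n^{2/3}/4$ outgoing edges.
The factor $16^{-\ell}$ also marks the limit of the construction.
Each digit retains only a constant fraction of the witnesses of the digit below it, so there is room for only $O(\log n)$ digits.
\end{remark}

\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:simulation}]
Fix $s$, $x$ and $\KK_s$.
Let $u_g$ be the current node of height $g$, and let $u_{\ell+1}$ be the root.
We compare the run on $x$ with the \emph{reference run}, which differs from Definition~\ref{def:run} in two ways:
\begin{itemize}
\item every block of a current node is rejected, regardless of $x$;
\item guards that are current nodes are disregarded when deciding whether to refuse a write.
\end{itemize}
Let $a_s(x)$ be the answer computed from the record and the final vector of the reference run, as in Definition~\ref{def:phi}.
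Parts~\eqref{it:free} and~\eqref{it:size} of Lemma~\ref{lem:basic} also hold for this run, and part~\eqref{it:guard} holds for its old guards.
Until Claim~III, all notation refers to the reference run.

No write is refused before an old node becomes a guard.
Once this happens, only descendants of that node are visited, and they are all old.
The siblings preceding a current node are old, and a visited current node always becomes a guard.
Hence, for some $h\in\{0,\dots,\ell\}$, the visited current nodes are $u_\ell,\dots,u_{h+1}$, and all other visited nodes are old.
Exactly one of the following holds.
\begin{enumerate}[(A)]
\item We have $h=0$, and the run ends when the leaf $u_1$ becomes a guard.
\item We have $h\ge1$, and an old child $v$ of $u_{h+1}$ becomes a guard.
\item We have $h\ge1$, and old children of $u_{h+1}$ are passed until $|N|<|N_{u_{h+1}}|/2$. The final write in step~(4) is then performed.
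\end{enumerate}
The run cannot stop for lack of a sibling at height $h$, since $u_h$ comes after all old children of $u_{h+1}$.

\smallskip
\noindent{\it Claim I: The record, the number $h$, the case and the sets $N_v$ are determined by $x$ and $\KK_s$.
The final vector depends, in addition, only on the key of leaf $s$.}

A visit of a current node records $2|N|/k$ ones and leaves $N$ unchanged.
Whether a block of an old node is accepted depends on $x$, on $N$ and on the key of that node.
Old guards only take into account writes made after they became guards, and these use old keys.
This proves the first statement.
For the second, every coordinate is last written by an old node, except in case~(A), where the coordinates in $N_{u_1}$ are last written by leaf $s$.

Thus $a_s$ depends only on the permitted keys.

\smallskip
\noindent{\it Claim II: There is a set $E\subseteq N_{u_{h+1}}$, determined by $x$ and $\KK_s$, such that
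\begin{equation}\label{eq:E}
  |E|\ \ge\ \frac{t_h}{4k}\,|N_{u_{h+1}}|\enspace ,
\end{equation}
and every write performed by an old node on a coordinate $i\in E$ puts $-x_i$ there.}

Recall that every coordinate written at a passed node in step~(2) is removed from $N$.

In case~(A), take $E=N_{u_1}$.
No old node writes on this set, and $t_0=k$.

In case~(B), let $E$ be the set of witnesses for $v$ at the end of the run.
Then
\[
  |E|\ \ge\ \frac{t_h}{k}\,|N_v|\ \ge\ \frac{t_h}{2k}\,|N_{u_{h+1}}|\enspace .
\]
A coordinate $i\in E$ is not written by an old node before the visit of $v$.
It receives $w^v_i=-x_i$ during this visit and stays intact afterwards.

In case~(C), more than $|N_{u_{h+1}}|/2$ coordinates are removed from $N$ at the children of $u_{h+1}$.
The accepted blocks account for at most $rk$ of them, and $rk\le|N_{u_{h+1}}|/4$ by Lemma~\ref{lem:basic}\eqref{it:size}.
So the rejected blocks of these children contain at least $|N_{u_{h+1}}|/4$ coordinates.
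Let $E$ consist of the coordinates in these blocks at which $x$ differs from the sign vector of the respective child.
Each block contributes at least $t_h$ elements, which gives~\eqref{eq:E}.
Each $i\in E$ is written exactly once by an old node, and it receives $-x_i$.
This proves Claim~II.

\smallskip
For $h<g\le\ell$, define
\[
  E_g=\bigl\{\, i\in E \bigm| w^{u_j}_i=-x_i \text{ for all } j \text{ with } h<j\le g \,\bigr\}\enspace .
\]
We call the keys \emph{good} if, for each such $g$, every block of $u_g$ contains at least $t_g$ elements of $E_g$.

\smallskip
\noindent{\it Claim III: If the keys are good, then \textup{(i)} and \textup{(ii)} hold.}

Let $i\in E_g$.
Then $i\in N_{u_g}$ and $w^{u_g}_i=-x_i$.
After $u_g$ becomes a guard, the reference run writes on $i$ only at old nodes and at the nodes $u_j$ with $h<j<g$.
All these writes put $-x_i$ there.
So $i$ remains a witness for $u_g$ until the end of the reference run.

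Consider the first moment at which the true run departs from the reference run.
There are two possibilities.
The true run might accept a block of some $u_g$.
This is impossible, since $x$ differs from $w^{u_g}$ in at least $t_g$ coordinates of the block.
Or it might refuse, because of some guard $u_g$, a write that the reference run performs.
This is also impossible, since all elements of $E_g$ are still witnesses after that write.
Hence the two runs coincide, which is~(i).

For~(ii), note that a final witness $i$ of any guard has $f_i(x)=-x_i$.
If $h<\ell$, then $u_\ell$ is a guard with at least $t_\ell|N_{u_\ell}|/k\ge 16^{-\ell}n/2$ witnesses.
If $h=\ell$, then we are in case~(B) or~(C), and $f_i(x)=-x_i$ for all $i\in E$.
Here $|E|\ge16^{-\ell}n/4$ by~\eqref{eq:E}.
This proves Claim~III.

\smallskip
It remains to bound the probability that the keys are not good.
The keys of the current nodes are independent of $\KK_s$.
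By Claims~I and~II, the number $h$ and the sets $E$ and $N_{u_g}$ are fixed.
Each block of $u_g$ is therefore a uniformly random $k$-element subset of $N_{u_g}$.
Independently of it, $E_g$ contains each element of $E$ independently with probability $p=2^{h-g}$.
By~\eqref{eq:E} and Lemma~\ref{lem:basic}\eqref{it:size},
\[
  \frac{kp|E|}{|N_{u_g}|}\ \ge\ 2^{h-g}\cdot\frac{t_h}{4}\cdot2^{h+1-g}
  \ =\ \frac{4^{g-h}}{2}\,t_g\ \ge\ 2t_g\enspace ,
\]
where we used $t_h=16^{g-h}t_g$.
By Lemma~\ref{lem:sampling}, the block contains fewer than $t_g$ elements of $E_g$ with probability at most $e^{-t_g/4}\le\exp(-2^{\ell-2})$.
The current nodes have at most $\ell n/k\le n$ blocks in total.
The union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We treat randomized algorithms here and quantum algorithms in the Appendix.
By fixing the random bits, we may assume that the algorithm is deterministic.
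We regard its output as query number $q+1\le r^\ell$.

Run the algorithm with simulated answers: its $s$th query $x^{(s)}$ is answered by $a_s(x^{(s)})$.
If an answer makes the algorithm misbehave, let it continue with a fixed vertex.
The maps $a_1,\dots,a_{s-1}$ are determined by $\KK_s$, and hence so is $x^{(s)}$.
By Proposition~\ref{prop:simulation}, with probability at least $1-\eps$ the $s$th answer is correct and $x^{(s)}$ is not the minimum.
With probability at least $1-(q+1)\eps$, this holds for all $s\le q+1$.
In that event, the simulated execution is the true one, and its output is wrong.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For arbitrary large $n$, let $\ell$ be maximal with $n'=2^{12\ell+1}\le n$, and construct $\varphi$ on $Q_{n'}$.
Extend it to $Q_n$ by adding $2^{3n'}$ times the binary number formed by the other $n-n'$ coordinates.
The extension is injective.
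It is a sum of completely unimodal functions of disjoint sets of coordinates, so it is completely unimodal.
A query to it amounts to one query to $\varphi$ and an explicitly known operation on the answer.

Since $\ell>(\log n-13)/12$, we have
\[
  r^\ell\ >\ 2^{(\log n-13)^2/24}\ >\ n^{(\log n)/25}
\]
for large $n$.
By Theorem~\ref{thm:explicit}, the probability of success is at most $2^{12\ell^2+2}\,n\exp(-2^{\ell-2})$.
As $2^\ell=\Theta(n^{1/12})$, this is at most $2^{-n^{1/13}}$ for large $n$.
\end{proof}

\section{Connection with linear programming}

\subsection{LP-type problems}

We recall the framework of~\cite{MSW96}.
An \emph{LP-type problem} consists of a finite set $H$ of constraints and a function $\omega\colon 2^H\to\mathbb{R}\cup\{-\infty\}$.
For all $G\subseteq G'\subseteq H$ and $c\in H$, it is required that
\begin{itemize}
\item $\omega(G)\le\omega(G')$, and
\item if $-\infty<\omega(G)=\omega(G')<\omega(G'\cup\{c\})$, then $\omega(G)<\omega(G\cup\{c\})$.
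\end{itemize}
A \emph{basis} is a set of finite value all of whose proper subsets have smaller value.
The \emph{combinatorial dimension} is the largest size of a basis.
Given an initial basis, the task is to find a basis of value $\omega(H)$.
The \emph{primitive operations} take a basis $G$ and a constraint $c$.
They test whether $\omega(G\cup\{c\})>\omega(G)$, or they return a basis of value $\omega(G\cup\{c\})$ contained in $G\cup\{c\}$.

\begin{corollary}\label{cor:lptype}
Every randomized algorithm that solves all LP-type problems with $2n$ constraints and combinatorial dimension $n$, with probability at least $1/2$, needs $n^{\Omega(\log n)}$ primitive operations in the worst case.
\end{corollary}
\begin{proof}
We use the standard translation from cubes, see~\cite{Mat94,Gar02}.
Let $\varphi$ be completely unimodal on $Q_n$ and let $H=[n]\times\{+,-\}$.
For $G\subseteq H$, the set
\[
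  F(G)=\{\,x\in Q_n\mid (i,x_i)\in G\text{ for all } i\,\}
\]
is a face or empty.
Put $\omega(G)=-\min_{x\in F(G)}\varphi(x)$, and $\omega(G)=-\infty$ if $F(G)$ is empty.

The first axiom is clear.
In the second, $F(G)$ and $F(G')$ have the same minimum $x$, and some edge of $F(G'\cup\{c\})$ leaves $x$.
This edge is not in $F(G')$, so it has a direction $i$ with $c=(i,-x_i)$.
Hence it also lies in $F(G\cup\{c\})$, which gives $\omega(G\cup\{c\})>\omega(G)$.

The bases are the sets $\{(i,x_i)\mid i\in[n]\}$ for $x\in Q_n$.
Both primitive operations at such a basis can be read off from $f(x)$, and the optimal basis is the minimum of $\varphi$.
Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Tropical linear programs}

We return to the system~\eqref{eq:tlp}.
Its feasibility is decided by a mean payoff game~\cite{AGG12}, which reduces to a discounted game and to a simple stochastic game~\cite{ZP96}.
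These games give rise to completely unimodal functions and to LP-type problems, in which a query evaluates a strategy against the best reply~\cite{Lud95,BV05,Hal07}.
By Theorem~\ref{thm:main} and Corollary~\ref{cor:lptype}, a polynomial bound for a method based on such queries has to use more than these axioms.

The situation is different once the orientation is known to have a short description.
This follows from the usual halving argument of learning theory~\cite{Lit88}.

\begin{proposition}\label{prop:halving}
If a unique sink orientation is known to belong to a family $\mathcal{C}$, then its sink can be found with at most $\log|\mathcal{C}|+1$ vertex evaluations.
\end{proposition}
\begin{proof}
Call the members of $\mathcal{C}$ that agree with all answers so far \emph{candidates}.
If there is a vertex at which no target is shared by more than half of the candidates, evaluate it.
Otherwise, let $f(x)$ be the majority target at each vertex $x$.
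For any two vertices, some candidate agrees with $f$ at both.
So $f$ satisfies~\eqref{eq:sw} and has a sink, which we evaluate.
In both cases, we find the true sink or discard at least half of the candidates.
\end{proof}

Under any fixed reduction, the tropical linear programs of encoding length at most $L$ induce at most $2^{L+1}$ orientations.
So $L+2$ evaluations suffice for them, if the time between evaluations is not counted.
Likewise, linear complementarity problems with a P-matrix induce only $2^{O(n^3)}$ orientations of $Q_n$~\cite{FGKS14}, so $O(n^3)$ evaluations suffice.
A smaller gap between realizable and general orientations, within a special family, was found by Weber and Widmer~\cite{WW23}.
Theorem~\ref{thm:main} shows that the gap is superpolynomial in general.

\appendix
\section{Missing proofs}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Let $X=|B\cap E'|$ and $\mu=kp|E|/|N|$.
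Put $c_i=1-p/2$ for $i\in E$ and $c_i=1$ for $i\in N\setminus E$.
Given $B$, the expectation of $2^{-X}$ is $\prod_{i\in B}c_i$.
By Maclaurin's inequality, the average of these products over all $k$-element sets $B$ is at most the $k$th power of the average of the $c_i$.
Hence
\[
  \EE\,2^{-X}\ \le\ \Bigl(1-\frac{\mu}{2k}\Bigr)^k\ \le\ e^{-\mu/2}\ \le\ e^{-t}\enspace .
\]
Markov's inequality gives $\Pr(X<t)\le(2/e)^t\le e^{-t/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit} for quantum algorithms]
The oracle $O$ acts by $|x,b\rangle\mapsto|x,b+(\varphi(x),f(x))\rangle$, where answers are encoded in a finite abelian group.
The algorithm alternates $q$ calls to $O$ or its inverse with fixed unitary maps, and then measures its output register.
Let $O_s$ be the oracle defined in the same way by $a_s$.
Let $\psi_s$ be the state just before the $s$th call if the earlier calls go to $O_1,\dots,O_{s-1}$ instead of $O$.
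Let $\psi_{q+1}$ be the final state of this simulated execution.
Each $\psi_s$ is determined by $\KK_s$.

Let $P_s$ be the projection onto the queries $x$ with $a_s(x)\ne(\varphi(x),f(x))$.
Let $\Pi$ be the projection onto the states whose output register holds the minimum of $\varphi$.
We condition on $\KK_s$ and apply Proposition~\ref{prop:simulation} to each $x$, weighted by its probability in the state $\psi_s$.
This gives
\[
  \EE\|P_s\psi_s\|^2\le\eps\quad(s\le q),\qquad \EE\|\Pi\psi_{q+1}\|^2\le\eps\enspace .
\]
Moreover, $\|(O-O_s)\psi_s\|\le2\|P_s\psi_s\|$, and the same holds for the inverses.
Replacing the calls one at a time, we see that the true final state $\psi$ satisfies
\[
  \|\Pi\psi\|\ \le\ \|\Pi\psi_{q+1}\|+2\sum_{s=1}^q\|P_s\psi_s\|\enspace .
\]
By the triangle inequality in $L^2$, the probability of success is $\EE\|\Pi\psi\|^2\le(2q+1)^2\eps$.
\end{proof}

\end{document}
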